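\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bU}{\mathbb U}
\newcommand{\bL}{\mathbb L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tB}{\widetilde B}
\newcommand{\GD}{\Gamma\backslash D}
\DeclareMathOperator{\codim}{codim}
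\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}

\begin{document}

\title[Period mappings and number fields]{Period mappings with dense Hodge loci are defined over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wp\subset\GD$ be the image of a period map that is not assumed to come from geometry. Simpson's motivicity conjecture predicts that the underlying variation of Hodge structure is pulled back from one defined over a number field. We prove this when the derived Mumford--Tate group is $\Q$-simple and the Hodge locus of positive period dimension is Zariski dense. We also show that the $\ell$-adic local systems then have finite Galois orbits. In weight two this covers every variation with full orthogonal monodromy and more than $h^{2,0}$ moduli. With at least $2h^{2,0}$ moduli we prove the analogue of Kazhdan's theorem: every Galois conjugate of the variation is again an integral variation of Hodge structure. The main point is that a variation admits no deformation preserving its Hodge loci.
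\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An arithmetic quotient of a Hermitian symmetric domain is defined analytically, but it turns out to be algebraic and even arithmetic. By Baily and Borel it is quasi-projective. It has a model over a number field (see \cite{Fa}), and by Kazhdan \cite{Ka} its conjugates under $\Aut(\C)$ are again such quotients.

For a non-classical period domain $D$ one looks for these properties on the images $\wp\subset\GD$ of period maps. Green, Griffiths, Laza and Robles \cite{GGLR}, motivated by moduli of surfaces with $p_g=2$, conjectured that $\wp$ has a projective completion of Baily--Borel type. The algebraic side is now understood. Bakker--Brunebarbe--Tsimerman \cite{BBT} proved that $\wp$ is quasi-projective, and Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT} constructed a completion $\wp^{\mathrm{BB}}$. Both theorems hold for arbitrary integral variations, and both produce varieties over $\C$. This paper concerns the arithmetic side.

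\subsection{Fields of definition of period maps}\label{S:setup}
Let $\bV$ be a polarized variation of $\Z$-Hodge structure on a smooth connected quasi-projective complex variety $B$. Write $V$ for its rational fibre, $M$ for its generic Mumford--Tate group, $G=M^{\mathrm{der}}$, and $D$ for the connected Mumford--Tate domain \cite{GGK}. We assume that the monodromy $\rho$ takes values in a neat arithmetic group $\Gamma\subset G(\Q)\cap G(\R)^+$ preserving the lattice. This always holds after a finite \'etale cover, and it makes the local monodromies unipotent. We have the period map and its image
\[
\Phi:B\to\GD,\qquad \wp=\overline{\Phi(B)}.
\]
The filtered flat bundle $(\cV,\nabla,F)$ of $\bV$ is algebraic, with regular singularities \cite{De1,Sc}. One says that $\bV$ is \emph{defined over} $\Qb$ if $(B,\cV,\nabla,F)$ is.

Simpson conjectured that every $\bV$ is of geometric origin \cite[Conjecture 12.4]{Si3}. Since families of varieties can be spread out over $\Qb$, one is led to the following.

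\begin{conjecture}\label{conj}
$\bV$ is the pull-back of a polarized variation of $\Z$-Hodge structure defined over $\Qb$.
\end{conjecture}

It is easy to spread out $(B,\cV,\nabla,F)$. The difficulty is that the monodromy may vary in the resulting family, and the integral structure is then lost.

\begin{remark}[\emph{Earlier work}]
The conjecture holds when $\Phi$ maps to a Shimura variety. It also holds when the local system is rigid, because then the monodromy cannot vary; see \cite[\S4]{Si2}, and \cite{EG} for the integrality of conjugates. To our knowledge these are the only general cases available without a hypothesis of geometric origin. Voisin \cite{Vo} and Klingler--Otwinowska--Urbanik \cite{KOU} \emph{assume} that $\bV$ is defined over $\Qb$, and deduce the same for many of its Hodge loci. We argue in the opposite direction. For variations without an integral structure see \cite{BL}.
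\end{remark}

Our main result makes no assumption of rigidity or of geometric origin.

\begin{theorem}\label{T:main}
Assume that $G$ is $\Q$-simple, and that
\begin{equation}\label{E:hyp}
\dim\wp>\codim_D D'\quad\text{for some Mumford--Tate subdomain }D'\subsetneq D .
\end{equation}
Then Conjecture \ref{conj} holds. More precisely, there are a smooth connected quasi-projective variety $X$ over $\Qb$, an embedding $B\hookrightarrow X_\C$, and a period map $X_\C\to\GD$ extending $\Phi$, whose variation $\bU$ has the following properties.
\begin{enumerate}
\item[(i)] $\bU$ is defined over $\Qb$.
\item[(ii)] For a model of $X$ over a number field $K$, the isomorphism class of $\bU\otimes\Q_\ell$ has a finite orbit under $\mathrm{Gal}(\Qb/K)$, of size bounded independently of $\ell$.
\end{enumerate}
\end{theorem}

Property (ii) is the hypothesis of the non-abelian Tate conjecture \cite[\S5.1]{Li}.

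\begin{remark}[\emph{The hypothesis}]
For $\Q$-simple $G$, condition \eqref{E:hyp} holds exactly when the Hodge locus of positive period dimension is Zariski dense in $B$; see \cite[Theorem 3.1]{BKU} and \cite[Theorem 1.9]{KU}. So either that locus lies in a proper subvariety, or $\bV$ comes from a number field. We use only the numerical form \eqref{E:hyp}.
\end{remark}

Call an irreducible period image \emph{maximal} if it is not properly contained in another one in $\GD$. Every irreducible period image lies in a maximal one. In the classical case the only maximal one is $\GD$. As in \cite{GGLR}, we work with a finite cover coming from a Stein factorization.

\begin{corollary}\label{C:BB}
In the situation of Theorem \ref{T:main}, suppose that $\wp$ is maximal. Then $\wp$ is the period image of a variation defined over $\Qb$. The Stein factorization of its extended period map is a finite cover of $\wp^{\mathrm{BB}}$ defined, with its polarization, over a number field.
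\end{corollary}

Now let $D$ be a period domain of weight two, with $h^{2,0}=p$ and $\dim V\ge5$, so that $G=\mathrm{SO}(V,Q)$. It is non-classical when $p\ge2$. Noether--Lefschetz subdomains have codimension $p$, so Theorem \ref{T:main} applies as soon as
\[
\dim\wp>p .
\]
For the domains of the H- and I-surfaces of \cite{GGLR}, this means every Hodge generic period map with at least three moduli. With more moduli we can also conjugate.

\begin{theorem}\label{T:conj}
Let $D$ be a weight two period domain as above, and assume $\dim\wp\ge2p$. For every $\sigma\in\Aut(\C)$ there is a polarized variation of $\Z$-Hodge structure $\bV^\sigma$ on $B^\sigma$ such that
\begin{enumerate}
\item[(i)] its filtered flat bundle and polarization are $(\cV,\nabla,F,Q)^\sigma$;
\item[(ii)] for every $\ell$, the \'etale sheaf $\bV^\sigma\otimes\Z_\ell$ is the conjugate of $\bV\otimes\Z_\ell$.
\end{enumerate}
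\end{theorem}

Thus $\bV$ has the compatible realizations that the cohomology of a family of varieties would have (compare the absolute variations of \cite{Kr}).

\begin{remark}[\emph{Limits of the results}]
We do not prove that $\bV$ is of geometric origin. Also, \eqref{E:hyp} never holds in level at least three \cite[Theorem 3.3]{BKU}, so our method says nothing about Conjecture \ref{conj} there.
\end{remark}

\subsection{A rigidity property of Hodge loci}
Let $\fg$ be the Lie algebra of $G$. We use the same letter for the corresponding weight zero variation on $B$. Let $\bW$ be a weight zero variation that is a direct sum of variations $\bV_\Q^{\otimes a}\otimes(\bV_\Q^*)^{\otimes b}$. A \emph{Hodge section} $(Z,s)$ of $\bW$ consists of a morphism $Z\to B$ from a smooth connected quasi-projective variety, and a flat rational section $s$ of $\bW|_Z$ of type $(0,0)$. It gives a morphism of variations $\fg|_Z\to\bW|_Z$, $x\mapsto x\cdot s$.

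\begin{theorem}\label{T:rigid}
Under the hypotheses of Theorem \ref{T:main}, there are such a $\bW$ and finitely many Hodge sections $(Z_i,s_i)$ for which the map
\begin{equation}\label{E:res}
H^1(B,\fg)\longrightarrow\bigoplus_iH^1(Z_i,\bW),\qquad
\alpha\longmapsto(\alpha|_{Z_i}\cdot s_i)_i,
\end{equation}
is injective.
\end{theorem}

The local system may deform, but the theorem says that it cannot deform together with the flat sections $s_i$. Unlike the lattice, these sections are algebraic data, so they can be included when we spread out. This gives Theorem \ref{T:main}.

To prove Theorem \ref{T:rigid} we attach a mixed period map to a class in the kernel. Typical Hodge loci of $\Phi$ become atypical intersections for this map, and the Ax--Schanuel theorem excludes them. This use of Ax--Schanuel is modelled on the geometric Zilber--Pink theorem of \cite{BKU}. For Shimura varieties, the idea of recognizing a local system from its restrictions to special subvarieties appears in \cite{DLLZ}.

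\section{Hodge loci and extended Hodge bundles}\label{S:basics}

We keep the notation of \S\ref{S:setup}, and assume from now on that $G$ is $\Q$-simple and $d=\dim\wp>0$. By Andr\'e's normality theorem \cite{An}, the image of $\rho$ is then Zariski dense in $G$. Let $\phi:\tB\to D\subset\check D$ be the lift of $\Phi$ to the universal cover. The form of the Ax--Schanuel theorem that we need is Lemma \ref{L:AS} in the Appendix.

\subsection{Hodge loci}\label{S:loci}
The \emph{locus of Hodge classes} of an integral polarized variation on $B$ is the space of pairs $(b,v)$, with $v$ a rational Hodge class at $b$. By Cattani--Deligne--Kaplan \cite{CDK}, its connected components are algebraic varieties, finite over $B$. The smooth locus of an irreducible component carries a tautological flat section.

Let $D'\subset D$ be a Mumford--Tate subdomain of codimension $c$. It is open in a smooth projective subvariety $\check D'\subset\check D$. Put
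\[
\mathcal I=\{(b,g)\in\tB\times G(\R)^+:\ \phi(b)\in gD'\}.
\]
This is a real analytic manifold, and $\mathcal I\to\tB$ is a surjective submersion. The projection $\mathcal I\to G(\R)^+$ is a submersion at $(b,g)$ exactly when $\phi$ is transverse to $gD'$ at $b$. Let $\mathcal I^\circ$ be the open set of such points. The next lemma is essentially due to Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES}.

\begin{lemma}\label{L:trans}
If $c\le d$, then $\mathcal I^\circ\ne\emptyset$.
\end{lemma}

\begin{proof}
Take $(b,g)\in\mathcal I$ with $b$ very general. The germ of $\phi^{-1}(gD')$ at $b$ is cut out by $c$ equations. By Lemma \ref{L:AS}, applied with $\fu=0$, $\psi=\phi$ and $Y=g\check D'$, it has no component of codimension less than $c$. So the equations have an isolated zero on a general $c$-dimensional disc through $b$. Such a zero persists under small perturbations. Hence the image of $\mathcal I$ contains a neighborhood of $g$, and Sard's theorem gives the result.
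\end{proof}

\subsection{Extended Hodge bundles}\label{S:bundles}
Let $Z$ be smooth, with a projective normal crossing compactification $\overline Z$ and a fixed ample class. Let $\bL$ be a polarizable complex variation on $Z$ with unipotent local monodromy. Its canonical extension $(\mathcal L_{\mathrm e},\nabla,F)$ commutes with tensor operations and pull-backs \cite{De1,Sc}. Let $\DR(\bL)$ be the filtered logarithmic de Rham complex, and $(\Gr_F\mathcal L_{\mathrm e},\theta)$ the logarithmic system of Hodge bundles. We use three standard facts.

\begin{enumerate}
\item[(H1)] (Saito \cite{Sa}.) If $\bL$ is rational of weight zero, then $H^1(Z,\bL)$ has a mixed Hodge structure of weights $\ge1$, functorial in $Z$ and $\bL$. The map $\mathbb H^1(\overline Z,F^1\DR(\bL))\to H^1(Z,\bL_\C)$ is injective, with image $F^1$.
\item[(H2)] (Simpson \cite{Si1}, Mochizuki \cite{Mo}.) If $\bL$ is irreducible, then $(\Gr_F\mathcal L_{\mathrm e},\theta)$ is slope stable with vanishing rational Chern classes. Every logarithmic system of Hodge bundles with these two properties arises from such an $\bL$.
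\item[(H3)] (\cite{Sc,Mo}.) The Hodge components of a flat section of $\bL$ are flat. Passing to $\Gr_F^a$ identifies the flat sections of Hodge degree $a$ with the sections of $\Gr^a_F\mathcal L_{\mathrm e}$ over $\overline Z$ that are killed by $\theta$.
\end{enumerate}

The following uniqueness statement goes back to Simpson.

\begin{lemma}\label{L:filt}
Let $F$ and $F'$ be Griffiths transverse filtrations of a logarithmic flat bundle, with $\operatorname{rk}F^a=\operatorname{rk}F'^a$ for all $a$. If both graded Higgs bundles are stable, then $F=F'$.
\end{lemma}

\begin{proof}
Let $k\ge0$ be minimal with $F^a\subset F'^{a-k}$ for all $a$. If $k>0$, the identity induces a nonzero map of Higgs bundles $\Gr_F\to\Gr_{F'}$ of degree $-k$. Both are stable of the same slope, so the map is injective. This is impossible on the lowest nonzero graded piece.
\end{proof}

\subsection{Conjugation}
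For $\sigma\in\Aut(\C)$, a superscript $\sigma$ on an algebraic object denotes base change along $\sigma$. Conjugation preserves regular singularities, irreducibility of flat bundles, canonical extensions, stability, and the vanishing of rational Chern classes. We identify complex local systems with regular singular algebraic flat bundles \cite{De1}. In particular, global flat sections are algebraic and can be conjugated.

\section{Proofs of the arithmeticity results}\label{S:proofs}

We begin with Theorem \ref{T:conj}. There the Hodge loci meet one another, and one sees directly how they determine the local system. We then deduce Theorem \ref{T:main} from Theorem \ref{T:rigid}, which is proved in Section \ref{S:core}.

\subsection{The case of weight two}
Assume the hypotheses of Theorem \ref{T:conj}, and set
\[
\mathcal N=\{(b,v):\ b\in\tB,\ v\in V_\R\cap V_b^{1,1}\}.
\]
Call two points $(b,v_1),(b,v_2)$ of $\mathcal N$ \emph{partners} if the map
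\[
T_b\tB\to V_b^{0,2}\oplus V_b^{0,2},\qquad \xi\mapsto(\theta_\xi v_1,\theta_\xi v_2),
\]
is onto. Equivalently, $\mathcal N\times_{\tB}\mathcal N\to V_\R\times V_\R$ is a submersion at that pair. Since $2p\le d\le p\,h^{1,1}$, we have $h^{1,1}\ge2$. Two independent Hodge classes define a subdomain of codimension $2p$, so partners exist by Lemma \ref{L:trans}.

Let $\mathcal N^\circ$ be the open set of points having a partner, and $\tB^\circ$ its image in $\tB$. For fixed $b$, surjectivity is a Zariski open condition on $(v_1,v_2)$. So it holds for some real pair if and only if it holds for some pair in $\Gr^1_F\cV_b$. It follows that $\tB^\circ$ is the complement of a proper complex analytic subset, and is connected.

Call $(b,v)$ \emph{rational} if $v\in V$. The map $\mathcal N^\circ\to V_\R$ is a submersion, so a rational point of $\mathcal N^\circ$ gives a smooth point of the locus of Hodge classes. Let $\mathcal S$ be the set of pairs $(Z,s)$, where $Z$ is the smooth locus of an irreducible component through such a point, and $s$ is the tautological section.

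\begin{definition}
A \emph{marked system} on $B$ is a complex local system $\bL$ of rank $\dim V$, with a flat nondegenerate symmetric form $Q'$ and a flat section $s'$ of $\bL|_Z$ for each $(Z,s)\in\mathcal S$, such that
\begin{equation}\label{E:gram}
Q'\bigl(s_1'(z_1),s_2'(z_2)\bigr)=Q\bigl(s_1(z_1),s_2(z_2)\bigr)\in\Q
\end{equation}
whenever $z_1\in Z_1$ and $z_2\in Z_2$ have the same image in $B$. We call the $s'$ \emph{marks}. Marked systems on $B^\sigma$ are defined using the varieties $Z^\sigma$ and the same rational numbers.
\end{definition}

\begin{proposition}\label{P:unique}
Any two marked systems on $B^\sigma$ are isomorphic by an isometry preserving the marks.
\end{proposition}

\begin{proof}
Conjugation of flat bundles preserves \eqref{E:gram}, because the numbers are rational. So we may take $\sigma=1$, and compare a marked system $\bL$ with $\bV_\C$. Trivialize $\bL$ on $\tB$, with fibre $L$. The marks assign a vector $m(x)\in L$ to each rational $x\in\mathcal N^\circ$. This assignment is $\pi_1(B)$-equivariant, and is locally constant on each rational fibre of $\mathcal N^\circ\to V_\R$.

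Let $x_1,x_2$ be partners, not necessarily rational. Choose neighborhoods $U_i$ of $x_i$ that map with connected fibres onto open sets $\Omega_i\subset V_\R$. Then $m|_{U_i}$ comes from a function $m_i:\Omega_i\cap V\to L$. After shrinking the $\Omega_i$, for every $(v_1,v_2)\in\Omega_1\times\Omega_2$ there is a $b$ with $(b,v_i)\in U_i$ for both $i$. By \eqref{E:gram},
\[
Q'\bigl(m_1(v_1),m_2(v_2)\bigr)=Q(v_1,v_2)\qquad(v_i\in\Omega_i\cap V).
\]
Each $\Omega_i$ contains a basis of $V$. The identity shows that $m_i$ takes it to a basis of $L$. It then shows that each $m_i$ is the restriction of a linear isomorphism $V_\C\to L$.

We obtain a locally constant map $A:\mathcal N^\circ\to\mathrm{Isom}(V_\C,L)$. It satisfies $m(b,v)=A(b,v)v$ at rational points, and
\[
Q'\bigl(A(x_1)\,\cdot\,,A(x_2)\,\cdot\,\bigr)=Q\qquad\text{for partners }x_1,x_2 .
\]
Two points of $\mathcal N^\circ$ over the same $b$ have a common partner, since two nonempty Zariski open sets meet. So $A$ depends only on $b$. As $\tB^\circ$ is connected, $A$ is constant. It is therefore an equivariant isometry. It takes $s$ to $s'$ at one point of each $Z$, hence everywhere.
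\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conj}]
Let $\bL$ be the local system of $(\cV,\nabla)^\sigma$. It is irreducible, and is marked by $Q^\sigma$ and the $s^\sigma$. Let $\Sigma$ be the set of all parallel transports of values of marks to a fixed fibre $L$. By irreducibility, $\Sigma$ spans $L$.

\emph{Step 1: rational structure.} For $\tau\in\Aut(\C)$, the local system $\bL\otimes_{\C,\tau}\C$ is also marked. By Proposition \ref{P:unique}, $\tau$ fixes $Q^\sigma(x,y)$ for all $x,y\in\Sigma$. So these numbers are rational, and the $\Q$-span of $\Sigma$ is a rational structure $\bL_\Q$ on $\bL$.

\emph{Step 2: lattice.} Let $\bL_\ell$ be the $\Z_\ell$-local system on $B^\sigma(\C)$ obtained by conjugating the \'etale sheaf $\bV\otimes\Z_\ell$. Conjugating $Q$ and the sections $s$, and extending scalars along an embedding $\Q_\ell\hookrightarrow\C$, gives a marked system. Proposition \ref{P:unique} yields an isometry $\bL_\Q\otimes\Q_\ell\cong\bL_\ell\otimes\Q_\ell$ preserving the marks.

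Choose a basis of $L$ in $\Sigma$. For almost all $\ell$ it lies in $\bL_\ell$ and has unit Gram determinant, so it is a basis of $\bL_\ell$. Hence there is a lattice $\bV^\sigma\subset\bL_\Q$ whose completions are the $\bL_\ell$. This gives (ii).

\emph{Step 3: Hodge structure.} By (H2), the system $(\Gr_F\cV_{\mathrm e},\theta)^\sigma$ comes from a polarizable complex variation $\bL'$ on $B^\sigma$. The form $Q$ and the sections $s$ have classes in $\Gr_F$ that are killed by $\theta$. By (H3), their conjugates define a flat form on $\bL'$ and flat sections over the $Z^\sigma$. The numbers \eqref{E:gram} can be computed in $\Gr_F^1$, so $\bL'$ is marked. Thus $\bL'\cong\bL$. By Lemma \ref{L:filt}, the Hodge filtration of $\bL'$ is $F^\sigma$.

Since $\bL$ is irreducible, the flat Hermitian form polarizing $\bL'$ is a real multiple of $Q^\sigma(x,\bar y)$, where the bar refers to $\bL_\Q$. Also $(F^1)^\sigma$ is the $Q^\sigma$-orthogonal of $(F^2)^\sigma$. So $F^\sigma$ defines Hodge structures of weight two on $\bL_\Q$, polarized by $\pm Q^\sigma$. A mark is a nonzero real $(1,1)$ class with $Q^\sigma(s^\sigma,s^\sigma)=Q(s,s)$, so the sign is $+$.
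\end{proof}

\subsection{Rigidity of representations with fixed vectors}
Let $\pi$ and $\pi_1,\dots,\pi_k$ be finitely generated groups, with homomorphisms $\pi_i\to\pi$. Let $W$ be a representation of $G$. Consider the affine $\Q$-scheme
\[
\mathcal R=\{(r,w_1,\dots,w_k)\in\mathrm{Hom}(\pi,G)\times W^k:\ r(\pi_i)\text{ fixes }w_i\}.
\]
Call a geometric point \emph{rigid} if the map $H^1(\pi,\fg)\to\bigoplus H^1(\pi_i,W)$, $\alpha\mapsto(\alpha\cdot w_i)_i$, is injective.

\begin{lemma}\label{L:const}
On an irreducible component of $\mathcal R_{\Qb}$ containing a rigid point, the functions $\operatorname{tr}(r(\gamma)\mid V)$, $\gamma\in\pi$, are constant.
\end{lemma}

\begin{proof}
It suffices to prove this along a formal arc $(r_t,w_{i,t})$ starting at a rigid point $(r,w_i)$. Suppose $r_t\equiv r\bmod t^n$ with $n\ge1$, and write $r_t(\gamma)\equiv(1+t^n\alpha(\gamma))r(\gamma)\bmod t^{n+1}$. Then $\alpha$ is a cocycle. Let $w_{i,n}$ be the coefficient of $t^n$ in $w_{i,t}$. For $\gamma\in\pi_i$, the equation $r_t(\gamma)w_{i,t}=w_{i,t}$ gives
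\[
\alpha(\gamma)w_i=w_{i,n}-r(\gamma)w_{i,n}.
\]
So $\alpha$ is a coboundary. After conjugating the arc by an element congruent to $1$ modulo $t^n$, we have $r_t\equiv r\bmod t^{n+1}$. By induction the traces are constant.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Choose $\bW$ and $(Z_i,s_i)$ as in Theorem \ref{T:rigid}. With $\pi=\pi_1(B)$ and $\pi_i=\pi_1(Z_i)$, they give a rigid point of $\mathcal R$.

\subsubsection*{Step 1: spreading out}
Let $P$ be the regular singular flat $G$-torsor on $B$ with monodromy $\rho$. Consider the following finite set of algebraic data: $B$ and the $Z_i$, with base points and normal crossing compactifications; the maps $Z_i\to B$; the torsor $P$ with its connection; the extension $\cV_{\mathrm e}$; and the flat sections $s_i$.

These data are the fibre, at a $\Qb$-generic point $t_0\in T(\C)$, of a family of such data over a smooth connected affine $\Qb$-variety $T$. The connections in this family are relative to $T$. Let $X\to T$ be the family with fibre $B$. After shrinking $T$, the compactifications have relative normal crossings. Then $X$ and the families of the $Z_i$ are topological fibre bundles over $T(\C)$.

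Over a small ball about $t_0$, the monodromy representations and the flat sections define a holomorphic map to $\mathcal R(\C)$. Its image lies in one irreducible component. By Lemma \ref{L:const} the traces are constant on the ball. By analytic continuation they are constant on the universal cover of $T(\C)$. Since $\rho$ is semisimple, $\pi_1(T(\C),t_0)$ fixes the isomorphism class of $\bV_\Q$.

\subsubsection*{Step 2: extending the variation}
We use the non-abelian theorem of the fixed part, in the form proved by Esnault--Kerz \cite[Theorem 1.1 and Remark 1.3]{EK}. It concerns a smooth morphism of quasi-projective manifolds having a relative normal crossing compactification and a section. Suppose that a polarized $\Q$-variation on one fibre admits a lattice, and that its local system has a finite orbit under the fundamental group of the base. Then, after a finite \'etale base change, it extends to a polarized $\Q$-variation on the total space, which admits a lattice and has the same generic Mumford--Tate group.

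This applies by Step 1. Finite \'etale covers of $T_\C$ are defined over $\Qb$, so we obtain an extension $\bU$ on $X_\C$. Its connected algebraic monodromy group is $G$. Hence the preimage of $\Gamma$ in $\pi_1(X(\C))$ has finite index. It contains the image of $\pi_1(B)$, so after another finite \'etale cover of $T$ the monodromy lies in $\Gamma$. This gives the period map $X_\C\to\GD$ extending $\Phi$.

\subsubsection*{Step 3: the de Rham model}
Choose $t_1\in T(\Qb)$, and let $Z_i'\to B'\subset X$ be the fibres over $t_1$. They are defined over $\Qb$. Transport along a path from $t_0$ to $t_1$ gives flat rational sections $s'_i$ over $Z_i'$, for which the analogue of \eqref{E:res} on $B'$ is injective. Since $H^0(B',\fg)=0$, the restriction $H^1(X_\C,\fg)\to H^1(B',\fg)$ is injective too. So $(\bU,s_i')$ is a rigid point of the scheme $\mathcal R'$ attached to $\pi_1(X(\C))$ and the $\pi_1(Z_i'(\C))$.

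Repeat Step 1 for $(\bU,s_i')$, this time keeping $X$, the maps $Z_i'\to X$ and the compactifications constant. Specialize to a $\Qb$-point of the parameter space. We get a regular singular flat bundle on $X$, defined over $\Qb$, whose monodromy has the same character as $\bU$. Taking its irreducible constituents, we see that every irreducible constituent of the flat bundle of $\bU$ has a model over $\Qb$.

Now $\bU_\C$ is a direct sum of complex variations with irreducible local systems \cite[Proposition 1.13]{De2}. By (H2) and Lemma \ref{L:filt}, the Hodge filtration of each summand is invariant under $\Aut(\C/\Qb)$ acting through such a model. It is therefore defined over $\Qb$. This proves (i).

\subsubsection*{Step 4: Galois orbits}
Enlarge $K$ so that the maps $Z_i'\to X$ are defined over $K$. Let $\tau\in\mathrm{Gal}(\Qb/K)$. Pull back by $\tau$ the \'etale $G(\Q_\ell)$-local system of $\bU$ and the sections $s_i'$. This gives a point of $\mathcal R'(\Q_\ell)$. It is rigid, because the injectivity in question can be tested in \'etale cohomology. By Lemma \ref{L:const}, the number of characters of the semisimple local systems $\tau^*(\bU\otimes\Q_\ell)$ is at most the number of irreducible components of $\mathcal R'_{\Qb}$. This proves (ii). \qed

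\begin{proof}[Proof of Corollary \ref{C:BB}]
The period image of $\bU$ is irreducible and contains $\wp$, so it equals $\wp$. Let $\overline X$ be a normal crossing compactification over $\Qb$. The extended Griffiths bundle $\Lambda_{\mathrm e}=\bigotimes_a\det F^a_{\mathrm e}$ is defined over $\Qb$. By \cite[Theorems 1.1 and 1.2]{BFMT}, the period map extends to $\overline X_\C\to\wp^{\mathrm{BB}}$, and a power of $\Lambda_{\mathrm e}$ is the pull-back of an ample line bundle. The Stein factorization is therefore $\operatorname{Proj}\bigoplus_mH^0(\overline X_\C,\Lambda_{\mathrm e}^m)$, which is defined over $\Qb$.
\end{proof}

\section{Cohomology along Hodge loci}\label{S:core}

In this section we prove Theorem \ref{T:rigid}.

\subsection{Formulation of the result}
Let $D'$ be as in \eqref{E:hyp}, of codimension $c<d$. Its Mumford--Tate group is reductive, so it is the stabilizer of a rational vector $w$ in a weight zero sum $W$ of tensor spaces. Then $D'$ is a connected component of the locus in $D$ where $w$ is a Hodge class \cite{GGK}, and $w\in F^0W$ for every $F\in\check D'$.

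Let $\bW$ be the corresponding variation. Let $\mathcal K\subset H^1(B,\fg)$ be the intersection, over all Hodge sections $(Z,s)$ of $\bW$, of the kernels of $\alpha\mapsto\alpha|_Z\cdot s$. Since $H^1(B,\fg)$ is finite dimensional, it suffices to prove
\begin{equation}\label{E:K}
\mathcal K=0 .
\end{equation}

We will need one piece of linear algebra.

\begin{lemma}\label{L:lin}
Let $\fu\subset\fg_\C$ be a nonzero ideal, let $g\in G(\R)^+$, and let $F\in gD'$. Then $\fu\cdot gw\not\subset F^1W$.
\end{lemma}

\begin{proof}
The largest ideal of $\fg_\C$ killing $w$ is defined over $\Q$. It is proper, since $D'\ne D$, and so it is zero. Thus $\fu\cdot gw=g(\fu\cdot w)\ne0$. The simple factors of $\fg_\R$ are absolutely simple, because $\fg_\R$ has an inner Cartan involution. So $\fu$, and with it $\fu\cdot gw$, is stable under complex conjugation. But $F^1W\cap\overline{F^1W}=0$ in weight zero.
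\end{proof}

\subsection{Proof of \eqref{E:K}}
Suppose $\mathcal K\neq0$. By (H1) it is a mixed Hodge structure of weights $\ge1$, so there is a class $0\ne\alpha\in F^1\mathcal K_\C$. Let $\fu$ be the sum of those simple ideals of $\fg_\C$ in which $\alpha$ has a nonzero component. It is a direct summand of the complex variation $\fg_\C$, and $\alpha\in\mathbb H^1(\overline B,F^1\DR(\fu))$.

\subsubsection*{Step 1: a mixed period map}
Represent $\alpha$ by an algebraic \v Cech cocycle $(a_i,a_{ij})$. Here the $a_i$ are closed logarithmic one-forms with values in $F^0\fu$, the $a_{ij}$ are sections of $F^1\fu$, and $a_j-a_i=\nabla a_{ij}$. The local solutions of
\[
\nabla u_i=a_i,\qquad u_j-u_i=a_{ij}
\]
form a torsor under the local system $\fu$. So there is a solution on $\tB$. In a flat trivialization it satisfies $u_i(\gamma b)=\rho(\gamma)u_i(b)+\beta(\gamma)$, where the cocycle $\beta$ represents $\pm\alpha$. Modulo $F^1$, the $u_i$ glue to a single section $u$. Put
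\[
E=G_\C\ltimes\fu,\qquad
\mathcal D=\{(F,x):\ F\in\check D,\ x\in\fu/F^1\fu\}.
\]
The variety $\mathcal D$ is homogeneous under $E$, and
\[
\psi=(\phi,u):\tB\longrightarrow\mathcal D
\]
is equivariant for $r=(\rho,\beta):\pi_1(B)\to E$.

The flat affine bundle with monodromy $r$ is obtained from the flat bundle of $\fu$ by gluing with the translations $a_{ij}$ and adding $a_i$ to the connection. These data are algebraic with logarithmic poles, and the $u_i$ are the local zero sections. So $\psi$ is algebraic in the sense of the Appendix.

We claim that $r$ has Zariski dense image. The closure surjects onto $G_\C$, so it meets $\fu$ in an ideal $\fu'$. Its image in $G_\C\ltimes\fu/\fu'$ is then a Levi subgroup. Levi subgroups are conjugate, so $\alpha$ vanishes in $H^1(B,\fu/\fu')$. By the choice of $\fu$, this forces $\fu'=\fu$.

\subsubsection*{Step 2: rational translates}
For $(b,g)\in\mathcal I^\circ$, let $A_{b,g}$ be the germ of $\phi^{-1}(gD')$ at $b$. It is smooth of codimension $c$. Along it $gw\in F^0W$, so $u\cdot gw$ is well defined modulo $F^1W$. Consider the condition
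\begin{equation}\label{E:star}
\text{there is an } m\in W_\C\text{ with }\quad u(y)\cdot gw\equiv m\ \bmod F^1_yW\quad\text{for all }y\in A_{b,g}.
\end{equation}

We show that \eqref{E:star} holds when $g$ is rational. In that case $A_{b,g}$ is the germ at $(b,gw)$ of the locus of Hodge classes of $\bW$. By \S\ref{S:loci}, it is a germ of a Hodge section $(Z,s)$ with $s=gw$. Since $\alpha\in\mathcal K_\C$, the class $\alpha|_Z\cdot s$ is zero in $H^1(Z,\bW_\C)$. By the injectivity in (H1), it is already zero in $\mathbb H^1(\overline Z,F^1\DR(\bW))$. So locally on $Z$ we have $a_i\cdot s=\nabla e$ for a section $e$ of $F^1\bW$. Then $u_i\cdot s-e$ is flat, which is \eqref{E:star}.

\subsubsection*{Step 3: real translates}
By Lemma \ref{L:trans} we can choose a small nonempty connected open set $U\subset\mathcal I^\circ$. By the implicit function theorem, the germs $A_{b,g}$ have parametrizations depending real analytically on $(b,g)\in U$. Comparing Taylor coefficients turns \eqref{E:star} into an infinite system of linear equations in the finitely many coordinates of $m$. Its coefficients are real analytic on $U$.

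There is a dense open set $U'\subset U$ on which both the matrix of this system and the augmented matrix have their maximal ranks. The map $U'\to G(\R)^+$ is open, and rational points are dense in $G(\R)^+$. So $U'$ contains a point with $g$ rational. By Step 2 the two ranks agree there. Hence \eqref{E:star} holds on all of $U'$.

\subsubsection*{Step 4: an atypical intersection}
The map $U'\to\tB$ is open, so we can choose $(b,g)\in U'$ with $b$ very general. Take $m$ as in \eqref{E:star}. Let $Y_0\subset g\check D'$ be the Zariski open set of those $F$ for which the linear map
\[
\fu/F^1\fu\to W_\C/F^1W,\qquad x\mapsto x\cdot gw,
\]
is nonzero. By Lemma \ref{L:lin} it contains $\phi(b)$. Set
\[
Y=\{(F,x)\in\mathcal D:\ F\in Y_0,\ \ x\cdot gw\equiv m\bmod F^1W\}.
\]
The variety $Y_0$ has codimension $c$ in $\check D$, and the second condition is nontrivial on every fibre over $Y_0$. So $\codim Y\ge c+1$. On the other hand $\psi(A_{b,g})\subset Y$, and $\codim A_{b,g}=c<d$. This contradicts Lemma \ref{L:AS}, and proves \eqref{E:K} and Theorem \ref{T:rigid}. \qed

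\appendix
\section{Review of the Ax--Schanuel theorem}

\subsection{Flat torsors}
A connected complex algebraic group is \emph{sparse} if no proper analytic subgroup is Zariski dense. A linear group whose Lie algebra $\mathfrak e$ is perfect is sparse. Indeed, a subalgebra with algebraic hull $\mathfrak e$ contains $[\mathfrak e,\mathfrak e]$.

\begin{theorem}[{Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite[Theorem A]{BCFN}}]\label{T:BCFN}
Let $P\to B$ be an algebraic flat $E$-torsor whose differential Galois group is $E$, with $E$ sparse. Let $A$ be an irreducible analytic germ contained both in a horizontal leaf and in an irreducible algebraic subvariety $P'\subset P$. If $\dim P'<\dim A+\dim E$, then the projection of $A$ lies in an irreducible subvariety of $B$ over whose smooth locus the Galois group is a proper subgroup of $E$.
\end{theorem}

For regular singular connections, the Galois group is the Zariski closure of the monodromy.

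\subsection{Germs through a very general point}
Keep the assumptions of Section \ref{S:basics}. Let $\fu\subset\fg_\C$ be an ideal, possibly zero, and put $E=G_\C\ltimes\fu$. Its Lie algebra is perfect. Let $r:\pi_1(B)\to E$ be a lift of $\rho$ with Zariski dense image, and $P$ the corresponding regular singular torsor. Let $\mathcal D$ be a homogeneous $E$-variety. We call an $r$-equivariant map $\psi:\tB\to\mathcal D$ \emph{algebraic} if the section of $P\times^E\mathcal D$ that it defines is algebraic. The lifted period map $\phi$ is an example.

\begin{lemma}\label{L:AS}
Let $\psi$ be algebraic, and let $b\in\tB$ lie over a very general point of $B$. Let $A$ be an irreducible analytic germ at $b$ with $\codim A<d$. Then every locally closed algebraic subset $Y\subset\mathcal D$ containing $\psi(A)$ has $\codim Y\le\codim A$.
\end{lemma}

\begin{proof}
We first recall an observation from the theory of Shafarevich maps \cite{Ko}. The smooth loci of the irreducible subvarieties of $B$ are the fibres of countably many algebraic families, which we may take to be topological fibre bundles with smooth connected total space. A very general point lies only on families that dominate $B$. For these, the fundamental group of the total space maps onto a subgroup of finite index in $\pi_1(B)$, and normalizes the image of the fundamental group of a fibre. So an irreducible subvariety through a very general point has connected algebraic monodromy group normal in $E$. We may also assume that $\phi$ has rank $d$ at $b$.

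Suppose $\codim Y>\codim A$. The map $\psi$ is the restriction to a leaf of an equivariant morphism $P\to\mathcal D$, which is smooth and surjective. So the lift of $A$ lies in an irreducible subvariety of $P$ of dimension at most
\[
\dim B+\dim E-\codim Y<\dim A+\dim E .
\]
By Theorem \ref{T:BCFN}, $A$ projects into a subvariety $B_1\subset B$ whose connected algebraic monodromy group $N$ is a proper normal subgroup of $E$.

The image of $N$ in $G_\C$ is the connected algebraic monodromy group of $\bV$ on $B_1$. It is normal and defined over $\Q$, so it is trivial or all of $G_\C$. In the second case $N\supset[N,\fu]=\fu$, and then $N=E$. So $\bV$ has finite monodromy on the smooth locus of $B_1$. By the theorem of the fixed part, $\phi$ is constant on $A$. This gives $\codim A\ge d$, a contradiction.
\end{proof}

\end{document}
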